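\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dimH}{\dim_{\rm H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Large Sets whose Pinned Distance Sets have Empty Interior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A strong form of the Falconer distance problem asks whether every compact set $E\subset\R^d$ of Hausdorff dimension greater than $\frac d2$ contains a point $x$ for which the pinned distance set $\{|x-y|:y\in E\}$ has non-empty interior. We show that the answer is negative for every $d\ge2$. There is a compact set of dimension $\frac{d+1}{2}$ whose pinned distance sets, at all of its points, are nowhere dense. In fact, the union of all the spheres which are centered in the set and meet the set is nowhere dense, and for this property the exponent $\frac{d+1}2$ is optimal.
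The same construction shows that the Peres--Schlag bound on the dimension of the set of lines onto which a set projects with empty interior is sharp, and that the exact threshold for pinned dot products is $\frac{d+2}{2}$.
\end{abstract}

\maketitle

\section{Introduction}

Given a compact set $E\subset\R^d$, $d\ge2$, and a point $x$, called the pin, consider
$$
\Delta_x(E):=\{|x-y|:y\in E\}.
$$
We ask how large $E$ has to be before $\Delta_x(E)$ must contain an interval for at least one $x\in E$. Let $s_d$ be the infimum of the numbers $s$ such that this happens for every compact $E\subset\R^d$ with $\dimH E>s$.

The lattice examples of Falconer \cite{Fal} give $s_d\ge\frac d2$. Falconer's conjecture says that above the exponent $\frac d2$ the full distance set $\Delta(E)=\bigcup_{x\in E}\Delta_x(E)$ has positive Lebesgue measure. A proof of it in all dimensions has recently appeared in \cite{OAI}; see also \cite{ILLLR}. Mattila and Sj\"olin \cite{MS} proved that $\Delta(E)$ contains an interval when $\dimH E>\frac{d+1}2$. For a single pin, the basic result is the following.

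\begin{theorem}[Peres, Schlag \cite{PS}]\label{PS}
Let $E\subset\R^d$ be compact with $\dimH E>2$. Then
\begin{align}
\dimH\{x\in\R^d:\Delta_x(E)\text{ has empty interior}\}&\le d+2-\dimH E,\label{PS1}\\
\dimH\{e\in S^{d-1}:\{e\cdot y:y\in E\}\text{ has empty interior}\}&\le d+1-\dimH E.\label{PS2}
\end{align}
In particular, $s_d\le\frac{d+2}{2}$.
\end{theorem}

Borges, Foster, Ou and Palsson \cite{BFOP} showed that $s_2\le\frac74$ and $s_3\le\frac{12}5$. Palsson and Psaromiligkos \cite{PP} obtained the exponent $\frac{d+2}{2}$ for a general class of functions in place of the distance. We are not aware of any earlier lower bound beyond $\frac d2$. It was therefore open whether Falconer's exponent governs this problem as well. We prove that it does not, in any dimension:
$$
s_d\ge\frac{d+1}{2}.
$$

Our starting point is the paper of Simon and Taylor \cite{ST}, where questions about interior are decided by asking whether a set meets every member of a family of curves. In one direction, they show in this way that the pinned distance sets of a product of thick Cantor sets contain intervals. In the other, they delete from the plane the unit circles centered at the rational points, and obtain a set $A$ of full measure, their ``Giant'', for which $A+S^1$ has no interior. They do not consider the threshold $s_d$.

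To build a Giant for pinned distances, one has to delete a dense family of spheres around each of uncountably many pins, and still leave a large set behind. We delete the spheres which \emph{pass through} the rational points. Thus, for a pin $x$ and $p\in\Q^d$, the forbidden distance is $|x-p|$. This choice has two features:
\begin{itemize}
\item for fixed $x$, the forbidden distances are dense in $(0,\infty)$;
\item for fixed $p$, inversion at $p$ turns all the forbidden spheres into hyperplanes, and a large grid of points can avoid a large grid of hyperplanes.
\end{itemize}

The following notation is used throughout.

\begin{definition}
\begin{enumerate}
\item $E^\circ$ is the interior of $E$. We write $B(x,\rho)$ for the open ball and $S(x,\rho)$ for the sphere, with $S(x,0)=\{x\}$.
\item For $x\in\R^d$ and $E\subset\R^d$ we put $x\cdot E:=\{x\cdot y:y\in E\}$.
\item For $F,E\subset\R^d$, the union of the spheres which are centered in $F$ and meet $E$ is
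$$
\mathcal U(F,E):=\bigcup_{x\in F,\ y\in E}S(x,|x-y|).
$$
It is compact when $F$ and $E$ are.
\item A finite Borel measure $\mu$ is \emph{$s$-Frostman} with constant $K$ if $\mu(B(x,\rho))\le K\rho^s$ for all $x$ and all $\rho>0$.
\end{enumerate}
\end{definition}

\subsection{Summary of main results}

\subsubsection{Main results for distances}
\begin{enumerate}
\item There is a compact set $E\subset\R^d$ of dimension $\frac{d+1}2$ such that $\Delta_x(E)$ is nowhere dense for every $x\in E$. (Theorem \ref{main}.)
\item If $\dimH F+\dimH E>d+1$, then $\mathcal U(F,E)^\circ\ne\emptyset$. This can fail at every point of the critical line. (Theorem \ref{spheres}.)
\item Known $L^2$ estimates give $s_d\le\frac{d(d+1)}{2d-1}$ for $d\ge3$. (Theorem \ref{upper}.) Together with (1), this locates $s_d$ in an interval of length $\frac14+O(\frac1d)$. We do not determine its exact value.
\end{enumerate}

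\subsubsection{Main results for projections and dot products}
\begin{enumerate}
\item The bound \eqref{PS2} is attained for every value of $\dimH E$ in $[2,d]$. (Theorem \ref{proj}.)
\item The analogue of $s_d$ for the sets $x\cdot E$ equals $\frac{d+2}{2}$. (Theorem \ref{dot}.)
\end{enumerate}

\section{Statements of the results}

\subsection{The case of distances}

Our main result is the following.

\begin{theorem}\label{main}
For every $d\ge2$ there is a compact set $E\subset\R^d$ with $\dimH E=\frac{d+1}{2}$ and
\begin{equation}\label{giant}
\mathcal U(E,E)\cap\Q^d=\emptyset.
\end{equation}
In particular, $\Delta_x(E)$ is nowhere dense for every $x\in E$.
\end{theorem}

We prove this in Section \ref{secmain}.

\begin{remark}
A compact set of dimension greater than $\frac{d^2}{2d-1}$ has a pinned distance set of positive Lebesgue measure, with the pin in the set \cite{Liu,DZ}. Since $\frac{d+1}2>\frac{d^2}{2d-1}$, some of the nowhere dense sets in Theorem \ref{main} have positive measure.
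\end{remark}

\begin{remark}
Consider any set of tuples of distances between points of $E$ in which one coordinate is a distance to a fixed pin $x\in E$. The pinned tree sets of \cite{BFOP} are an example. Its projection to that coordinate lies in $\Delta_x(E)$. So, for the set of Theorem \ref{main}, all such configuration sets have empty interior.
\end{remark}

No set of larger dimension satisfies \eqref{giant}, even if $\Q^d$ is replaced by another dense set.

\begin{theorem}\label{spheres}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] If $F,E\subset\R^d$ are compact and $\dimH F+\dimH E>d+1$, then $\mathcal U(F,E)^\circ\neq\emptyset$.
\item[(ii)] If $u,s\in[1,d]$ and $u+s=d+1$, then there are compact sets $F,E\subset\R^d$ with $\dimH F=u$, $\dimH E=s$ and $\mathcal U(F,E)\cap\Q^d=\emptyset$. In particular, $\Delta_x(E)$ is nowhere dense for every $x\in F$.
\end{enumerate}
\end{theorem}

Part (ii) is proved in Section \ref{secmain} and part (i) in Section \ref{secspheres}. Part (i) does not imply that $s_d=\frac{d+1}{2}$, because the distances missed by different pins need not come from spheres through common points. We have the following upper bound.

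\begin{theorem}\label{upper}
Let $d\ge3$, and let $E\subset\R^d$ be compact with $\dimH E>\frac{d(d+1)}{2d-1}$. Then $\Delta_x(E)^\circ\ne\emptyset$ for some $x\in E$. Consequently,
$$
\frac{d+1}{2}\le s_d\le\frac{d+1}{2}+\frac14+\frac{3}{4(2d-1)}.
$$
\end{theorem}

\begin{remark}
This upper bound equals $\frac{12}5$ for $d=3$ and is smaller than $\frac{d+2}2$ for every $d\ge3$. Its proof, in Section \ref{secupper}, is a direct combination of the work of Du and Zhang \cite{DZ} and Liu \cite{Liu} with the Sobolev inequality, and it may well be known to experts. In the plane, Theorem \ref{main} and \cite{BFOP} give $\frac32\le s_2\le\frac74$.
\end{remark}

\subsection{The case of projections and dot products}

For linear maps our examples match the known upper bounds exactly.

\begin{theorem}\label{proj}
Let $2\le s\le d$. There is a compact set $E\subset\R^d$ with $\dimH E=s$ and
$$
\dimH\{e\in S^{d-1}:(e\cdot E)^\circ=\emptyset\}=d+1-s.
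$$
\end{theorem}

The case $s=2$ is classical, and follows from the existence of Besicovitch sets (see \cite{Mat15}).

\begin{theorem}\label{dot}
For every $d\ge2$ there is a compact set $E\subset\R^d$ with $\dimH E=\frac{d+2}2$ such that $x\cdot E$ is nowhere dense for every $x\in E$. No compact set of larger dimension has this property.
\end{theorem}

These two theorems are proved in Section \ref{seclinear}.

\subsection{Avoiding flat relations}

All of our examples come from one proposition. It concerns relations which, in suitable coordinates, say that a point lies on a hyperplane.

\begin{definition}\label{flat}
Let $0\le\ell<\min\{m,n\}$ be an integer. A set $Z\subset\R^m\times\R^n$ is \emph{flat of rank $\ell$} if each point of $Z$ has an open neighborhood $U\times V$ with $\mathcal C^1$ submersions
$$
\alpha=(\alpha_0,\dots,\alpha_\ell):U\to\R^{\ell+1},\qquad
\beta=(\beta_0,\dots,\beta_\ell):V\to\R^{\ell+1}
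$$
such that
\begin{equation}\label{inc}
\alpha_0(x)-\beta_0(y)=\sum_{i=1}^{\ell}\alpha_i(x)\beta_i(y)
\qquad\text{for all }(x,y)\in Z\cap(U\times V).
\end{equation}
\end{definition}

\begin{proposition}\label{avoid}
Let $Z\subset\R^m\times\R^n$ be a countable union of sets which are flat of rank $\ell$.
\begin{enumerate}
\item[(i)] If $m=n$, there is a compact set $E\subset\R^n$ with $\dimH E=n-\frac\ell2$ such that $(x,y)\notin Z$ for all distinct $x,y\in E$.
\item[(ii)] If $\kappa,\lambda\ge0$ and $\kappa+\lambda=\ell$, there are compact sets $F\subset\R^m$ and $E\subset\R^n$ with $\dimH F=m-\kappa$, $\dimH E=n-\lambda$ and $(F\times E)\cap Z=\emptyset$.
\end{enumerate}
Each of these sets can be chosen disjoint from a given countable set.
\end{proposition}

\section{History and proof of Proposition \ref{avoid}}

\subsection{History}

The grids below are the standard extremal examples for incidences between points and hyperplanes. In the plane they are those of Elekes \cite{El}. Fractal versions of such grids were used by Eswarathasan, Iosevich and Taylor \cite{EIT} and, following Valtr, by Iosevich and Senger \cite{IS}. These papers show that the exponent $\frac{d+1}{2}$ is sharp in Falconer-type incidence estimates for certain functions other than the Euclidean distance. Passing between lines and circles through a common point by inversion is also a familiar device in discrete geometry. The scheme of treating one pair of neighborhoods at a time, at rapidly decreasing scales, is that of Keleti \cite{Kel} and M\'ath\'e \cite{Mathe}.

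The new observation is that, once the omitted distance is allowed to depend on the pin, these grids apply to the Euclidean distance itself.

\subsection{Preliminaries for the proof of Proposition \ref{avoid}}

\subsubsection{Two grids with no incidences}

For $0<\varepsilon\le\frac12$ let
$$
\psi_\varepsilon(t):=\varepsilon^{-1}\max\{0,\,1-\varepsilon^{-1}\dist(t,\Z)\}.
$$
This function is continuous and $1$-periodic, has mean $1$, is bounded by $\varepsilon^{-1}$, and is supported in $\{t:\dist(t,\Z)\le\varepsilon\}$.

Fix $\kappa,\lambda\ge0$ with $\kappa+\lambda=\ell$. For an integer $q\ge3$ put
$$
a:=\lceil q^{\lambda/\ell}\log q\rceil,\qquad b:=\lceil q^{\kappa/\ell}\log q\rceil,\qquad N:=ab.
$$
If $\ell=0$, take $a=b=q$ instead. As $q\to\infty$ we have
\begin{equation}\label{ab}
a,b\to\infty,\qquad \ell\,\frac{\log b}{\log N}\to\kappa,\qquad \ell\,\frac{\log a}{\log N}\to\lambda.
\end{equation}
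Given $0<c\le\frac18$, define two functions on $\R^{\ell+1}$ by
\begin{equation}\label{weights}
f_q(z):=\psi_c(Nz_0)\prod_{i=1}^\ell\psi_{c/b}(az_i),\qquad
\widetilde f_q(w):=\psi_c\left(Nw_0+\tfrac12\right)\prod_{i=1}^\ell\psi_{c/a}(bw_i).
\end{equation}

\begin{lemma}\label{grids}
Let $R>0$, and suppose that
\begin{equation}\label{c}
\bigl(2+\ell(2R+1)\bigr)c\le\tfrac14.
\end{equation}
If $z\in\supp f_q$, $w\in\supp\widetilde f_q$ and $|z|,|w|\le R$, then $z_0-w_0\ne\sum_{i=1}^\ell z_iw_i$.
\end{lemma}

\begin{proof}
For $1\le i\le\ell$ write $z_i=\frac{j_i}{a}+\theta_i$ and $w_i=\frac{k_i}{b}+\theta_i'$, where $j_i,k_i\in\Z$ and $|\theta_i|,|\theta_i'|\le c/N$. Then
$$
|Nz_iw_i-j_ik_i|=N\,|\theta_iw_i+(z_i-\theta_i)\theta_i'|\le(2R+1)c.
$$
Also, $N(z_0-w_0)$ is within $2c$ of $\Z+\frac12$. By \eqref{c}, the number $N(z_0-w_0-\sum_i z_iw_i)$ is within $\frac14$ of $\Z+\frac12$, so it is not zero.
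\end{proof}

\subsubsection{Restricting a density to a grid}

For a non-negative $g\in\mathcal C_c(\R^m)$ and $0<t\le m$ we write
$$
[g]_t:=\sup_{x\in\R^m,\ 0<\rho\le1}\rho^{-t}\int_{B(x,\rho)}g,
$$
which is finite. We say that $g_q\to g$ \emph{weakly} if $\int hg_q\to\int hg$ for every continuous $h$.

We call $(U,\alpha)$ a \emph{chart} if $U\subset\R^m$ is an open ball and $\alpha$ consists of the first $\ell+1$ coordinates of a $\mathcal C^1$ diffeomorphism $\varphi$ from a neighborhood of $\overline U$ onto an open subset of $\R^m$. By the Inverse Function Theorem, a submersion restricted to a small enough ball around a given point is a chart.

\begin{lemma}\label{thin}
Fix $c$. Let $(U,\alpha)$ be a chart in $\R^m$, let $G\in\mathcal C_c(U)$ be non-negative, and put $G_q:=G\cdot(f_q\circ\alpha)$. Then
\begin{enumerate}
\item[(a)] $G_q\to G$ weakly as $q\to\infty$;
\item[(b)] $\limsup_{q\to\infty}[G_q]_t<\infty$ for every $0<t<m-\kappa$.
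\end{enumerate}
The same holds with $\widetilde f_q$ and $\lambda$ in place of $f_q$ and $\kappa$.
\end{lemma}

\begin{proof}
Regard $f_q$ as a function on $\R^m$ which depends only on the first $\ell+1$ coordinates, so that $f_q\circ\alpha=f_q\circ\varphi$.

(a) After the change of variables $z=\varphi(x)$, it suffices to show that $\int Hf_q\to\int H$ for every $H\in\mathcal C_c(\R^m)$. The function $f_q$ is non-negative and has mean $1$ on every axis-parallel cube of side $1/a$. Since $a\to\infty$, the claim follows from the uniform continuity of $H$.

(b) Write $b=N^\gamma$, so that $0<\gamma<1$. If $J$ is an interval of length $\rho\le1$, then
\begin{equation}\label{onedim}
\int_J\psi_{c/b}(av)\,dv\le\min\left\{\frac{b\rho}{c},\ \rho+\frac1a\right\}\le\frac1c\,\rho^{1-\gamma}.
\end{equation}
The first inequality uses the bound $\psi_{c/b}\le b/c$ and the fact that $J$ is covered by $\lceil a\rho\rceil$ periods. For the second, if $\rho\le1/N$, then $b\rho\le\rho^{1-\gamma}$. If $\rho\ge1/N$,then $1/a=N^{\gamma-1}\le\rho^{1-\gamma}$, so that $\rho+1/a\le2\rho^{1-\gamma}$.

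By \eqref{onedim} and the bound $\psi_c\le1/c$, the integral of $f_q$ over an axis-parallel cube of side $\rho$ is at most $c^{-\ell-1}\rho^{m-\ell\gamma}$. On $U$, the map $\varphi$ is Lipschitz and its Jacobian is bounded away from zero. Hence $[G_q]_{m-\ell\gamma}\le C$, with $C$ independent of $q$. By \eqref{ab}, we have $m-\ell\gamma>t$ for all large $q$, and (b) follows.

For $\widetilde f_q$, exchange the roles of $a$ and $b$.
\end{proof}

The bound in (b) depends on the chart. The next lemma ensures that these constants do not accumulate when the construction is repeated.

\begin{lemma}\label{noloss}
Let $g,g_q\in\mathcal C_c(\R^m)$ be non-negative, with $\supp g_q\subset\supp g$ and $g_q\to g$ weakly. Let $0<t<t'\le m$, and suppose that $\limsup_q[g_q]_{t'}<\infty$. Then $\limsup_q[g_q]_t\le[g]_t$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta>0$ and, along a subsequence, balls $B(x_q,\rho_q)$ with $\rho_q\le1$ such that
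\begin{equation}\label{badball}
\int_{B(x_q,\rho_q)}g_q\ge([g]_t+\eta)\rho_q^t.
\end{equation}
The left side is at most $C\rho_q^{t'}$, so $\rho_q$ is bounded away from zero. The balls meet $\supp g$, so $x_q$ is bounded. We may therefore assume that $x_q\to x$ and $\rho_q\to\rho>0$. By weak convergence, the upper limit of the left side of \eqref{badball} is at most $\int_{B(x,\rho')}g$ for every $\rho'>\rho$. It is therefore at most $\int_{B(x,\rho)}g\le[g]_t\rho^t$, which contradicts \eqref{badball}.
\end{proof}

\subsection{Proof of Proposition \ref{avoid} (i)}

\begin{proof}
Let $Z=\bigcup_kZ_k$, where each $Z_k$ is flat of rank $\ell$, and let $D$ be the countable set to be avoided. Put
$$
\kappa=\lambda=\tfrac\ell2,\qquad s:=n-\tfrac\ell2,\qquad t_i:=(1-2^{-i})s\quad(i\ge1).
$$

\textbf{Step 1: a list of tasks.} Let $(x,y)\in Z_k$ with $x\ne y$. We can choose charts $(U,\alpha)$ and $(V,\beta)$ around $x$ and $y$ such that $U\cap V=\emptyset$ and \eqref{inc} holds on $Z_k\cap(U\times V)$. Choose also open balls $U'\ni x$ and $V'\ni y$ with $\overline{U'}\subset U$ and $\overline{V'}\subset V$. For each $k$, countably many of the products $U'\times V'$ cover the part of $Z_k$ off the diagonal.

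By a \emph{task} we mean either one of these countably many products, together with its index $k$ and its charts, or a point of $D$. Arrange all tasks in a sequence, with repetitions if there are only finitely many. (We may assume $D\neq\emptyset$.)

\smallskip
\textbf{Step 2: the induction.} Let $g_0\in\mathcal C_c(\R^n)$ be non-negative with $\int g_0=1$. We construct non-negative functions $g_j\in\mathcal C_c(\R^n)$ and numbers $M_j$, $j\geq1$, such that:
\begin{enumerate}
\item[(A)] $\supp g_j\subset\supp g_{j-1}$ and $\frac12<\int g_j<2$;
\item[(B)] $[g_j]_{t_i}<M_i$ for $1\le i\le j$;
\item[(C)] if the $j$-th task is a point $p$, then $p\notin\supp g_j$. If it is a product $U'\times V'$ with index $k$, then
$$
\bigl((U'\cap\supp g_j)\times(V'\cap\supp g_j)\bigr)\cap Z_k=\emptyset.
$$
\end{enumerate}
Suppose that $g:=g_{j-1}$ has been constructed. Set $M_j:=[g]_{t_j}+1$, so that
\begin{equation}\label{strict}
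[g]_{t_i}<M_i\qquad\text{for all }1\le i\le j.
\end{equation}

If the task is a point $p$, multiply $g$ by a continuous function with values in $[0,1]$ which vanishes near $p$ and equals $1$ outside a small ball around $p$. When this ball is small enough, the product $g_j$ satisfies (A), (B) and (C).

Now suppose that the task is a product $U'\times V'$. Let $R$ be a bound for $|\alpha|$ on $U$ and for $|\beta|$ on $V$, and fix $c$ satisfying \eqref{c}. Choose $\chi\in\mathcal C_c(U)$ and $\widetilde\chi\in\mathcal C_c(V)$ with values in $[0,1]$, equal to $1$ on $U'$ and on $V'$ respectively. Define
$$
g^{(q)}:=g\,(1-\chi-\widetilde\chi)+g\chi\cdot(f_q\circ\alpha)+g\widetilde\chi\cdot(\widetilde f_q\circ\beta).
$$
This function is continuous and supported in $\supp g$. It is non-negative because $U\cap V=\emptyset$.

By Lemma \ref{thin}, we have $g^{(q)}\to g$ weakly and $\limsup_q[g^{(q)}]_{t_{j+1}}<\infty$. By Lemma \ref{noloss} and \eqref{strict}, the function $g_j:=g^{(q)}$ satisfies (A) and (B) once $q$ is large enough.

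On the open set $U'$ we have $g_j=g\cdot(f_q\circ\alpha)$. Hence $\alpha(x)\in\supp f_q$ for every $x\in U'\cap\supp g_j$. In the same way, $\beta(y)\in\supp\widetilde f_q$ for every $y\in V'\cap\supp g_j$. By Lemma \ref{grids}, such a pair $(x,y)$ does not satisfy the equation in \eqref{inc}, so it is not in $Z_k$. This proves (C).

\smallskip
\textbf{Step 3: the limit.} Let $E_0:=\bigcap_j\supp g_j$. By (C), this compact set misses $D$, and $(x,y)\notin Z$ for all distinct $x,y\in E_0$.

By (A), a subsequence of the measures $g_j\,dx$ converges weakly to a non-zero measure $\mu$ supported on $E_0$. By (B), for every $i$,
$$
\mu(B(x,\rho))\le M_i\rho^{t_i}\qquad(x\in\R^n,\ 0<\rho\le1).
$$
The mass distribution principle gives $\dimH E_0\ge\sup_it_i=s$. If equality holds, take $E=E_0$. Otherwise, take for $E$ a compact subset of $E_0$ with positive and finite $s$-dimensional Hausdorff measure \cite[Chapter 8]{Mat95}.
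\end{proof}

\subsection{Proof of Proposition \ref{avoid} (ii)}

\begin{proof}
We use the given $\kappa,\lambda$ in \eqref{weights}, and run the same induction for two sequences, $g_j$ on $\R^m$ and $\widetilde g_j$ on $\R^n$. In (B), the exponents are $(1-2^{-i})(m-\kappa)$ for $g_j$ and $(1-2^{-i})(n-\lambda)$ for $\widetilde g_j$. The products $U'\times V'$ now cover all of $Z_k$, and no disjointness of $U$ and $V$ is required. At such a task we replace $g$ and $\widetilde g$ by
$$
g\,(1-\chi)+g\chi\cdot(f_q\circ\alpha)
\qquad\text{and}\qquad
\widetilde g\,(1-\widetilde\chi)+\widetilde g\,\widetilde\chi\cdot(\widetilde f_q\circ\beta),
$$
with the same large $q$. Lemmas \ref{thin} and \ref{noloss} give (A) and (B) for each sequence. Lemma \ref{grids} shows that $(U'\cap\supp g_j)\times(V'\cap\supp\widetilde g_j)$ misses $Z_k$. Step 3, applied to each sequence, produces $F$ and $E$.
\end{proof}

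\section{Proof of Theorem \ref{main} and Theorem \ref{spheres} (ii)}\label{secmain}

For $p\in\R^d$ and $y\ne p$ put
$$
\iota_p(y):=\frac{2(y-p)}{|y-p|^2}.
$$
This is a diffeomorphism from $\R^d\setminus\{p\}$ onto $\R^d\setminus\{0\}$. Expanding $|x-y|^2=|(x-p)-(y-p)|^2$, we obtain
\begin{equation}\label{key}
(x-p)\cdot\iota_p(y)-1=\frac{|x-p|^2-|x-y|^2}{|y-p|^2}.
\end{equation}

\begin{lemma}\label{sphereflat}
For every $p\in\R^d$, the set
$$
Z_p:=\{(x,y)\in\R^d\times\R^d:y\ne p,\ |x-y|=|x-p|\}
$$
is flat of rank $d-1$.
\end{lemma}

\begin{proof}
Use the coordinates $\xi=x-p$ and $\eta=\iota_p(y)$. By \eqref{key}, the set $Z_p$ is given by $\xi\cdot\eta=1$. Near a given point of $Z_p$, some coordinate of $\xi$ does not vanish, say $\xi_d$. There the equation reads
$$
\frac1{\xi_d}-\eta_d=\sum_{i=1}^{d-1}\frac{\xi_i}{\xi_d}\,\eta_i.
$$
This is \eqref{inc} with
$$
\alpha=\left(\frac1{\xi_d},\frac{\xi_1}{\xi_d},\dots,\frac{\xi_{d-1}}{\xi_d}\right),\qquad
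\beta=(\eta_d,\eta_1,\dots,\eta_{d-1}),
$$
and both of these maps are local diffeomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{avoid} (i) to $Z=\bigcup_{p\in\Q^d}Z_p$, with $\ell=d-1$. We obtain a compact set $E$, disjoint from $\Q^d$, such that
$$
\dimH E=d-\frac{d-1}{2}=\frac{d+1}2.
$$
Let $x,y\in E$ and $p\in\Q^d$. If $x\ne y$, then $(x,y)\notin Z_p$ and $y\ne p$, so $|x-y|\ne|x-p|$. If $x=y$, the same conclusion holds because $x\ne p$. This proves \eqref{giant}.

In other words, for each $x\in E$ the compact set $\Delta_x(E)$ is disjoint from $\{|x-p|:p\in\Q^d\}$. The latter set is dense in $[0,\infty)$, so $\Delta_x(E)$ is nowhere dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spheres} (ii)]
The numbers $\kappa=d-u$ and $\lambda=d-s$ are non-negative and have sum $d-1$. Apply Proposition \ref{avoid} (ii) to the same set $Z$, with $E$ disjoint from $\Q^d$. Then $|x-y|\ne|x-p|$ for all $x\in F$, $y\in E$ and $p\in\Q^d$, and we conclude as above.
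\end{proof}

\section{Proof of Theorems \ref{proj} and \ref{dot}}\label{seclinear}

Here we delete the hyperplanes which pass through the rational points. The resulting relation is homogeneous in both variables, and this lowers its rank by one.

\begin{lemma}\label{dotflat}
For every $p\in\R^d$, the set
$$
Z_p':=\{(x,y)\in\R^d\times\R^d:x\ne0,\ y\ne p,\ x\cdot y=x\cdot p\}
$$
is flat of rank $d-2$.
\end{lemma}

\begin{proof}
Put $\eta=y-p$, and fix a point of $Z'_p$. At this point there are indices $j\ne k$ with $x_j\ne0$ and $\eta_k\ne0$. Indeed, otherwise $x$ and $\eta$ would be non-zero multiples of the same coordinate vector, contrary to $x\cdot\eta=0$. Near this point we may divide the equation $x\cdot\eta=0$ by $x_j\eta_k$, which gives
$$
-\frac{x_k}{x_j}-\frac{\eta_j}{\eta_k}=\sum_{i\ne j,k}\frac{x_i}{x_j}\cdot\frac{\eta_i}{\eta_k}.
$$
This has the form \eqref{inc}, with $\alpha_0=-x_k/x_j$, $\beta_0=\eta_j/\eta_k$ and $d-2$ terms on the right. The maps $x\mapsto(x_i/x_j)_{i\ne j}$ and $y\mapsto(\eta_i/\eta_k)_{i\ne k}$ are submersions to $\R^{d-1}$, as required.
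\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
Apply Proposition \ref{avoid} (ii) to $\bigcup_{p\in\Q^d}Z'_p$, with $\kappa=s-2$ and $\lambda=d-s$. We obtain compact sets $F$ and $E$ with $0\notin F$, $E\cap\Q^d=\emptyset$, $\dimH F=d+2-s$ and $\dimH E=s$. For every $x\in F$, the set $x\cdot E$ misses the dense set $x\cdot\Q^d$. Hence $(e\cdot E)^\circ=\emptyset$ for every $e$ in
$$
\Theta:=\{x/|x|:x\in F\}.
$$
Since $F$ is contained in a Lipschitz image of $\Theta\times[0,1]$, we have $\dimH\Theta\ge\dimH F-1=d+1-s$. The matching upper bound is \eqref{PS2} when $s>2$, and it is trivial when $s=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dot}]
Apply Proposition \ref{avoid} (i) to $\bigcup_{p\in\Q^d}Z'_p$. We obtain a compact set $E$ of dimension $d-\frac{d-2}2=\frac{d+2}{2}$ which is disjoint from $\Q^d$. In particular, $0\notin E$. For $x\in E$, the compact set $x\cdot E$ meets the dense set $x\cdot\Q^d$ at most in the single point $x\cdot x$. So it is nowhere dense.

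Conversely, let $E$ be compact with $\dimH E>\frac{d+2}2$. Then $\dimH E>2$. As in the previous proof, the set $\{x/|x|:x\in E\setminus\{0\}\}$ has dimension at least $\dimH E-1$, which is greater than $d+1-\dimH E$. By \eqref{PS2}, there is $x\in E$ with $(x\cdot E)^\circ\ne\emptyset$.
\end{proof}

\section{Proof of Theorem \ref{spheres} (i)}\label{secspheres}

We need the standard estimate which underlies positive results on dot products; compare \cite{EIT}. We use the normalization $\widehat\mu(\xi)=\int e^{-2\pi ix\cdot\xi}\,d\mu(x)$.

\begin{lemma}\label{osc}
Let $\nu$ and $\mu$ be probability measures on $B(0,R)\subset\R^d$ which are, respectively, $u$-Frostman and $s$-Frostman with constant $K$. Then, with $C=C(d,R,K)$,
$$
\left|\iint e^{2\pi it\,\xi\cdot\eta}\,d\nu(\xi)\,d\mu(\eta)\right|\le C\,t^{-(u+s-d)/2}\qquad(t\ge1).
$$
\end{lemma}

\begin{proof}
Choose a Schwartz function $w$ with $|w|\ge1$ on $B(0,R)$ and $\supp\widehat w\subset B(0,1)$. Put $H(\xi):=w(\xi)\int e^{2\pi it\xi\cdot\eta}\,d\mu(\eta)$, so that
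$$
\widehat H(\zeta)=\int\widehat w(\zeta-t\eta)\,d\mu(\eta).
$$
Then $\|\widehat H\|_1\le C$ and $\|\widehat H\|_\infty\le Ct^{-s}$, and therefore $\|H\|_2^2\le Ct^{-s}$.

The function $\widehat H$ is supported in $B(0,(R+1)t)$. Let $\phi$ be a Schwartz function with $\widehat\phi=1$ on $B(0,R+1)$, and put $\phi_t(\xi)=t^d\phi(t\xi)$. Then $H=H*\phi_t$, so $|H|^2\le C|H|^2*|\phi_t|$. The Frostman condition gives $\int|\phi_t(\xi-\xi')|\,d\nu(\xi)\le Ct^{d-u}$ for all $\xi'$. Hence $\int|H|^2\,d\nu\le Ct^{d-u-s}$, and the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spheres} (i)]
By Frostman's lemma, $F$ and $E$ carry probability measures $\nu$ and $\mu$ which are $u$-Frostman and $s$-Frostman, with $u+s>d+1$. These measures have no atoms, so we can choose distinct points $x_0\in\supp\nu$ and $y_0\in\supp\mu$. Let $r:=|x_0-y_0|/10$. Replace $\nu$ and $\mu$ by their normalized restrictions to $B(x_0,r)$ and $B(y_0,r)$, and put $W:=B(2x_0-y_0,4r)$.

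For $p\in W$ and $y\in\supp\mu$ we have $15r\le|y-p|\le25r$. Since
$$
|\iota_p(y)-\iota_p(y')|=\frac{2|y-y'|}{|y-p|\,|y'-p|},
$$
the maps $\iota_p$ are bounded and bi-Lipschitz on $\supp\mu$, uniformly in $p\in W$.

Let $\Phi_p(x,y):=(x-p)\cdot\iota_p(y)$, and let $m_p$ be the image of $\nu\times\mu$ under $\Phi_p$. By Lemma \ref{osc},
$$
|\widehat{m_p}(t)|\le C(1+|t|)^{-(u+s-d)/2}\qquad(p\in W,\ t\in\R),
$$
and the right side is integrable. Moreover, $\widehat{m_p}(t)$ is continuous in $p$. By Fourier inversion and dominated convergence, $m_p$ has a density $h(p,\cdot)$, where $h$ is bounded and continuous on $W\times\R$. Consequently, by Fubini's theorem,
\begin{equation}\label{average}
\int_Wh(p,1)\,dp=\lim_{\varepsilon\to0}\frac1{2\varepsilon}\iint\mathcal L^d\bigl\{p\in W:|\Phi_p(x,y)-1|<\varepsilon\bigr\}\,d\nu(x)\,d\mu(y).
\end{equation}

For $x\in\supp\nu$ and $y\in\supp\mu$, the sphere $S(x,|x-y|)$ has radius between $8r$ and $12r$ and passes through the point $2x-y$. Also $B(2x-y,r)\subset W$. By \eqref{key}, the set in \eqref{average} contains all points of this ball within distance $c_1\varepsilon$ of the sphere, where $c_1>0$ depends only on $r$. Its measure is thus at least $c_2\varepsilon$ for small $\varepsilon$, with $c_2>0$ independent of $x$ and $y$. So \eqref{average} is positive.

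It follows that the open set $\{p\in W:h(p,1)>0\}$ is non-empty. For $p$ in this set, $1\in\supp m_p$. Hence $\Phi_p(x,y)=1$ for some $x\in\supp\nu$ and $y\in\supp\mu$. By \eqref{key}, this means that $p\in\mathcal U(F,E)$.
\end{proof}

\section{Proof of Theorem \ref{upper}}\label{secupper}

In this section $d\omega$ is the normalized surface measure on $S^{d-1}$. We write
$$
\mathcal A_tf(x):=\int f(x-t\omega)\,d\omega,\qquad
T_rg(x):=\int g(\omega)e^{2\pi ir\,x\cdot\omega}\,d\omega .
$$
We use two published results.

\begin{theorem}[Du, Zhang \cite{DZ}]\label{DZ}
Let $d\ge3$, $\frac d2<s<d$ and $0<\tau<\frac{(d-1)s}{d}$. If $\nu$ is a measure on the unit ball which is $s$-Frostman with constant $K$, then
$$
\int|\widehat\nu(r\omega)|^2\,d\omega\le C(d,s,\tau)\,K\,\nu(\R^d)\,r^{-\tau}\qquad(r\ge1).
$$
\end{theorem}

\begin{theorem}[Liu \cite{Liu}]\label{Liu}
For every Schwartz function $f$ and every $x\in\R^d$,
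$$
\int_0^\infty|\mathcal A_tf(x)|^2t^{d-1}\,dt=\int_0^\infty\bigl|T_r[\widehat f(r\,\cdot)](x)\bigr|^2r^{d-1}\,dr.
$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{upper}]
We may assume that $E\subset B(0,1)$. Fix $s$ with $\frac{d(d+1)}{2d-1}<s<\dimH E$, and an $s$-Frostman probability measure $\mu$ on $E$. By the choice of $s$, there are $\tau,\tau'$ with
\begin{equation}\label{tau}
d+1-s<\tau<\tau'<\frac{(d-1)s}d.
\end{equation}

We first pass to the usual dual form of Theorem \ref{DZ}:
\begin{equation}\label{dual}
\int|T_rg|^2\,d\mu\le Cr^{-\tau}\|g\|_{L^2(d\omega)}^2\qquad(r\ge1).
\end{equation}
Let $\|g\|_{L^2(d\omega)}=1$, and for $v>0$ let $X_v:=\{|T_rg|>v\}$. Then $\int_{X_v}|T_rg|\,d\mu=\int(T_rg)\,\theta\,d\mu$ for some function $\theta$ with $|\theta|\le\mathbf 1_{X_v}$. The measure $\theta\mu$ is a combination, with coefficients $\pm1,\pm i$, of four positive measures dominated by $\mu|_{X_v}$. Fubini's theorem, the Cauchy--Schwarz inequality and Theorem \ref{DZ} therefore give
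$$
v\,\mu(X_v)\le Cr^{-\tau'/2}\mu(X_v)^{1/2}.
$$
Thus $\mu(X_v)\le\min\{1,Cr^{-\tau'}v^{-2}\}$. As $|T_rg|\le1$, integration in $v$ yields $\int|T_rg|^2\,d\mu\le Cr^{-\tau'}(1+\log r)$. This proves \eqref{dual}.

Next, take a smooth Littlewood--Paley decomposition $\mu=\sum_{k\ge0}\mu_k$. Each $\mu_k$ is a Schwartz function, and for $k\ge1$ its Fourier transform is supported in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$. We have $\|\mu_k\|_1\le C$ and $\|\mu_k\|_\infty\le C2^{k(d-s)}$, so $\|\mu_k\|_2^2\le C2^{k(d-s)}$. Write $\nabla^2$ for the Laplacian. By Theorem \ref{Liu}, \eqref{dual} and Plancherel's theorem, for $k\ge1$,
\begin{equation}\label{L2}
\int\!\!\int_0^\infty\left(|\mathcal A_t\mu_k(x)|^2+2^{-4k}|\mathcal A_t\nabla^2\mu_k(x)|^2\right)t^{d-1}\,dt\,d\mu(x)\le C2^{k(d-s-\tau)}.
\end{equation}

Fix a compact interval $I\subset(0,\infty)$. The function $h(t)=\mathcal A_t\mu_k(x)$ satisfies Darboux's equation
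$$
Lh:=h''+\tfrac{d-1}{t}h'=\mathcal A_t\nabla^2\mu_k(x).
$$
With norms taken in $L^2(I)$, the inequality $\|h'\|\le\varepsilon\|h''\|+C_{I,\varepsilon}\|h\|$ gives $\|h''\|\le C_I(\|Lh\|+\|h\|)$. Hence the Sobolev inequality at scale $2^{-k}$ yields
$$
\sup_I|h|^2\le C_I\,2^k\left(\|h\|^2+2^{-4k}\|h''\|^2\right)\le C_I'\,2^k\left(\|h\|^2+2^{-4k}\|Lh\|^2\right).
$$
Combining this with \eqref{L2}, we obtain
$$
\int\sup_{t\in I}|\mathcal A_t\mu_k(x)|^2\,d\mu(x)\le C_I''\,2^{k(d+1-s-\tau)}.
$$

By \eqref{tau}, the right side decays geometrically in $k$. So, for $\mu$-almost every $x$, the series $\sum_k\mathcal A_t\mu_k(x)$ converges locally uniformly in $t\in(0,\infty)$. Up to a constant factor, $t^{d-1}$ times its sum is the density on $(0,\infty)$ of the image of $\mu$ under $y\mapsto|x-y|$. This density is continuous, and its integral is $1$ because $\mu$ has no atoms. It is therefore positive on an interval, and that interval is contained in $\Delta_x(E)$.
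\end{proof}

\end{document}
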